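\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\newcommand{\ah}{\bar{\mathbf{a}}}
\newcommand{\uL}{\underline{L}^2}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Stochastic homogenization on Carnot groups]{Optimal stochastic homogenization on Carnot groups via iterated resolvents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove optimal rates of homogenization for subelliptic divergence-form equations with random coefficients on every non-abelian Carnot group. The coefficients are symmetric, uniformly elliptic in the horizontal directions, stationary, and of finite range of dependence. We show that stationary correctors exist, that averages of their gradients and fluxes on scale $r$ fluctuate at order $r^{-Q/2}$, where $Q$ is the homogeneous dimension, and that the homogenization error is of order $\ep$. All estimates have almost Gaussian tails, and both rates are sharp. The proof is an induction over a sequence of resolvents. It uses no tiling, no skew-symmetric flux corrector and no large-scale Lipschitz estimate.
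\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}
This paper determines the rate of stochastic homogenization on Carnot groups. Let $\G$ be such a group, for instance the Heisenberg group. We denote its horizontal gradient by $\nabla=(X_1,\ldots,X_m)$, its dilations by $(\delta_\lambda)_{\lambda>0}$, and its homogeneous dimension by $Q$. The ball $B_r$ thus has volume proportional to $r^Q$. We assume throughout that $Q\ge3$, which only excludes $\R$ and $\R^2$. We study the operator
\[
L:=-\nabla\cdot\a\nabla=-\sum_{i,j=1}^m X_i\,\a_{ij}\,X_j,
\]
where $\a$ is a random field of symmetric $m$-by-$m$ matrices with eigenvalues in $[\Lambda^{-1},\Lambda]$. The field is stationary under left translations and has range of dependence at most one; see Subsection~\ref{ss.assump}. If $\G$ is not abelian, then $m<\dim\G$, so $L$ fails to be elliptic at every point.

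On large scales, $L$ behaves like $\bar L:=-\nabla\cdot\ah\nabla$ for a constant matrix $\ah$. On $\R^d$, the optimal rates for this approximation were found in \cite{AKM,GO2}. We show that the same rates hold on every Carnot group, with $Q$ in place of $d$. For a nonnegative random variable $X$, we write $X\le\O_s(\theta)$ if $\E[\exp((X/\theta)^s)]\le2$. The symbol $\uL$ denotes the $L^2$ norm normalized by volume.

\begin{theorem}[Optimal estimates on the correctors]\label{t.corr}
For every $s\in(0,2)$, there exists $C(s,\Lambda,\G)<\infty$ with the following property. For each unit vector $e\in\R^m$, the equation
\[
-\nabla\cdot\a(e+\nabla\phi_e)=0\qquad\text{in }\G
\]
has a stationary solution of mean zero such that
\begin{equation}\label{e.bounded}
\|\phi_e\|_{H^1(B_1)}\le\O_s(C).
\end{equation}
Moreover, for every $r\ge1$ and every deterministic $g\in H^1_0(B_r;\R^m)$ with $r\|\nabla g\|_{\uL(B_r)}\le1$,
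\begin{equation}\label{e.clt}
\Big|\fint_{B_r}g\cdot\nabla\phi_e\Big|+\Big|\fint_{B_r}g\cdot\big(\a(e+\nabla\phi_e)-\ah e\big)\Big|\le\O_s\big(Cr^{-\frac Q2}\big).
\end{equation}
\end{theorem}

For $\ep\in(0,1]$, we set $\a^\ep:=\a\circ\delta_{1/\ep}$ and $\phi_i^\ep:=\ep\,\phi_{e_i}\circ\delta_{1/\ep}$, where $(e_i)$ is the canonical basis of $\R^m$. Given a deterministic $f$, let $u^\ep,\bar u\in H^1(\G)$ solve
\begin{equation}\label{e.pde}
u^\ep-\nabla\cdot\a^\ep\nabla u^\ep=f,\qquad \bar u-\nabla\cdot\ah\nabla\bar u=f.
\end{equation}

\begin{theorem}[Optimal homogenization error]\label{t.error}
Let $N:=\lfloor Q/2\rfloor+2$. For every $s\in(0,2)$, there exists $C(s,\Lambda,\G)<\infty$ such that, for every $f\in H^N(\G)$ and $\ep\in(0,1]$,
\[
\|u^\ep-\bar u\|_{L^2(\G)}+\Big\|u^\ep-\bar u-\sum_{i=1}^m\phi_i^\ep X_i\bar u\Big\|_{H^1(\G)}\le\O_s\big(C\ep\|f\|_{H^N(\G)}\big).
\]
\end{theorem}

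Neither $r^{-Q/2}$ nor $\ep$ can be improved, whatever the group; see Proposition~\ref{p.sharp}. On the three-dimensional Heisenberg group, for example, the rate in \eqref{e.clt} is $r^{-2}$. We require no smoothness of the coefficients and no functional inequality for their law. We do not treat boundary value problems, non-symmetric coefficients, or laws that are only invariant under a lattice.

Several Euclidean tools are missing in this setting. Subadditive arguments are usually run on nested tilings by cubes, whereas a Carnot group need not contain a lattice. Horizontal derivatives commute neither with one another nor with the averaging operators that preserve stationarity. In particular, the divergence of a skew-symmetric matrix field need not be divergence-free, so the usual flux corrector is not available.

We now describe the proof. Let $r_k:=2^k$, and define
\begin{equation}\label{e.vk}
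v_{-1}:=\nabla\cdot(\a e),\qquad (1+r_k^2L)v_k=v_{k-1}\quad(k\in\N).
\end{equation}
Formally, $\phi_e=\sum_k r_k^2v_k$, and the main task is to show that $v_k$ has size $r_k^{-1-Q/2}$. If we replace $L$ by $\bar L$ in \eqref{e.vk}, the error is the divergence of $r_k^2(\a-\ah)\nabla v_k$. This field essentially has range of dependence $r_k$, so its averages obey the scaling of the central limit theorem. It is also weakly small compared with $r_k^2\nabla v_k$, provided that homogenization has already taken place on some much smaller scale. Finally, homogenization on a given scale follows from the smallness of a single earlier term $v_j$. These three facts close an induction. We start it with a pigeonhole argument, using that the series $\sum_k r_k^2\E[v_k^2]$ is bounded.

\subsection{Related works}
Qualitative stochastic homogenization on $\R^d$ goes back to \cite{Koz,PV}. Optimal rates were first proved with concentration inequalities for the law of the coefficients \cite{GO1,GNO}. Under a finite range of dependence, an algebraic rate with strong tail bounds was obtained in \cite{AS}, and the optimal estimates in \cite{AKM,GO2}. We refer to \cite{AKMbook,AK} for full accounts, and to \cite{AKL} for recent progress on the dependence on $\Lambda$. For $\G=\R^d$, the rates in our theorems are therefore known, and we only offer a short proof of them.

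On non-abelian groups, periodic homogenization has been studied in \cite{BMT,FT,FGN}, and was used in \cite{Ale} to analyze sub-Laplacians on groups of polynomial growth. Compactness results for $H$-convergence on Carnot groups are given in \cite{BFTT,Mai}. Qualitative stochastic homogenization of first-order Hamilton--Jacobi equations on Carnot groups is proved in \cite{DDMM}. For divergence-form equations with random coefficients of finite range, we know of no earlier rate of convergence on any non-abelian Carnot group.

Our argument draws on several known ideas. The sequence \eqref{e.vk} and the associated series for $\ah$ are due to Mourrat \cite{Mou} on the lattice, and to Hannukainen, Mourrat and Stoppels \cite{HMS} on $\R^d$. These works use them to compute $\ah$, and deduce the decay of $v_k$ from the existing optimal theory. Here we prove this decay directly. Propagating a central limit bound along a flow, by comparison with the homogenized flow, is the strategy that Gloria and Otto \cite{GO2} apply to the parabolic semigroup. The quantity $(\a-\ah)\nabla u$ is the homogenization commutator, see \cite{AKM,DGO}. Bounding it by averages of local and bounded defects, and finding a good scale by monotonicity of an energy, are ideas from the coarse-graining approach \cite{AS,AKMbook,AK}. We also use oscillating test functions \cite{MT} and hole filling \cite{Wid}. No homogenization result is assumed in the proofs.

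\subsection{Organization of the paper}
Section~\ref{s.not} contains the assumptions and the classical inequalities that we need. In Section~\ref{s.multi}, we construct and localize the sequence $(v_k)$. Section~\ref{s.coarse} converts the smallness of one term of this sequence into a bound on the commutator. The induction is carried out in Section~\ref{s.quant}. We prove the two theorems in Section~\ref{s.proofs}, and their sharpness in Section~\ref{s.sharp}.

\section{Assumptions, notation, and basic inequalities}\label{s.not}

It suffices to prove the theorems for $s\in(1,2)$, and we fix such an exponent. Unless stated otherwise, the constants $C<\infty$ and $c>0$ depend only on $(s,\Lambda,\G)$. We write $\N=\{0,1,\ldots\}$.

\subsection{Carnot groups and function spaces}
The group $\G$ is a simply connected Lie group whose Lie algebra splits as $V_1\oplus\cdots\oplus V_\iota$, with $[V_1,V_i]=V_{i+1}$ and $V_{\iota+1}=0$. It comes with a basis $X_1,\ldots,X_m$ of $V_1$, seen as left-invariant vector fields. The automorphism $\delta_\lambda$ acts on $V_i$ as multiplication by $\lambda^i$, and $Q:=\sum_i i\dim V_i$. We integrate against the Haar measure, which is bi-invariant. Each $X_i$ is skew-adjoint, and $\nabla\cdot F:=\sum_iX_iF_i$. Every constant $e\in\R^m$ is the gradient of a homomorphism from $\G$ to $\R$.

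We write $d$ for the left-invariant Carnot--Carath\'eodory distance, $0$ for the identity, $B(x,r)$ for open balls, and $B_r:=B(0,r)$. We have $|\nabla d(x,\cdot)|\le1$ almost everywhere. The space $H^N$ consists of functions whose horizontal derivatives of order at most $N$ belong to $L^2$, and $H^1_0$ is the closure of $C_c^\infty$ in $H^1$. We set
\[
\|f\|:=\|f\|_{L^2(\G)},\qquad \|f\|_{\uL(U)}:=\Big(\fint_U|f|^2\Big)^{\frac12}.
\]
A bound in $\uL$ on all balls of radius $r$ implies, up to a constant, the same bound on all larger balls. We call $f$ \emph{tempered} if $\exp(-\nu d(0,\cdot))f\in L^2$ for every $\nu>0$. We call it \emph{localized} if $\exp(\nu d(0,\cdot))f\in L^2$ for some $\nu>0$.

We use the Poincar\'e inequality of Jerison \cite{Jer} and the Sobolev inequality \cite{Fol}:
\begin{equation}\label{e.PS}
\Big\|u-\fint_{B_r}u\Big\|_{L^2(B_r)}\le Cr\|\nabla u\|_{L^2(B_r)},\qquad \|h\|_{L^{\frac{2Q}{Q-2}}(\G)}\le C\|\nabla h\|,
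\end{equation}
for $u\in H^1(B_r)$ and $h\in H^1(\G)$. In particular, $\|h\|\le Cr\|\nabla h\|$ for $h\in H^1_0(B_r)$.

We need two further results of Folland \cite[Sections 4 and 5]{Fol}. First, $H^N(\G)\subseteq L^\infty(\G)$ for $N>Q/2$. Second, if $\b$ is a constant positive definite symmetric matrix, then the sub-Laplacian $-\nabla\cdot\b\nabla$ is self-adjoint with domain $H^2(\G)$, and $1-\nabla\cdot\b\nabla$ is an isomorphism from $H^{N+2}(\G)$ onto $H^N(\G)$ for every $N\in\N$. By compactness, the inverse is bounded uniformly over $\Lambda^{-1}\le\b\le\Lambda$. Taking $N=0$ and dilating, we get for such $\b$ that
\begin{equation}\label{e.H2}
\|\nabla^2h\|\le C\|\nabla\cdot\b\nabla h\|\qquad(h\in H^2(\G)).
\end{equation}
If $Lu=f+\nabla\cdot F$ in $B_{2r}$, then testing with a cutoff gives the Caccioppoli inequality
\begin{equation}\label{e.cacc}
\fint_{B_r}|\nabla u|^2\le C\fint_{B_{2r}}\big(r^{-2}u^2+|uf|+|F|^2\big).
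\end{equation}

Fix a nonnegative $\psi\in C_c^\infty(B_1)$ of unit mass such that $\psi(t^{-1})=\psi(t)$, and set
\[
\psi_{x,r}(y):=r^{-Q}\psi\big(\delta_{1/r}(x^{-1}y)\big),\qquad (f)_r(x):=\int_\G\psi_{x,r}f.
\]
Since $\psi_{x,r}(y)=\psi_{y,r}(x)$, the map $f\mapsto(f)_r$ is self-adjoint. Moreover,
\begin{equation}\label{e.moll}
\|f-(f)_\rho\|_{L^2(B(x,r))}\le\rho\|\nabla f\|_{L^2(B(x,r+\rho))}.
\end{equation}
Indeed, $(f)_\rho(y)$ is an average of $f(yt)$ over $t\in B_\rho$. We integrate $\nabla f$ along the translate by $y$ of a geodesic from $0$ to $t$, and use the right invariance of the measure.

\subsection{Assumptions on the coefficients}\label{ss.assump}
The field $\a$ is measurable and symmetric, with $\Lambda^{-1}\Id\le\a\le\Lambda\Id$. For an open set $U$, let $\F(U)$ be the $\sigma$-algebra generated by the integrals of $\a$ against $C_c^\infty(U)$. We assume that:
\begin{itemize}
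\item for every $y\in\G$, the field $\a(y\,\cdot)$ has the same law as $\a$;
\item for some $\ell\in(0,1]$, the $\sigma$-algebras $\F(U)$ and $\F(V)$ are independent whenever $d(U,V)\ge\ell$.
\end{itemize}
Constants never depend on $\ell$. For $\lambda\ge1$, the field $\a\circ\delta_\lambda$ satisfies the same assumptions with $\ell/\lambda$ in place of $\ell$.

\subsection{Norms of random variables}
We work with the norm
\[
\|X\|_{(s)}:=\sup_{p\ge2}p^{-1/s}\,\E[|X|^p]^{1/p}.
\]
It is comparable to the smallest $\theta$ such that $|X|\le\O_s(\theta)$. Minkowski's inequality gives
\begin{equation}\label{e.mink}
\Big\|\Big(\int X_y^2\,dy\Big)^{\frac12}\Big\|_{(s)}\le\Big(\int\|X_y\|_{(s)}^2\,dy\Big)^{\frac12}.
\end{equation}
If an event $E$ has probability at most $2\exp(-T)$, then $\|\mathbf 1_E\|_{(s)}\le CT^{-1/s}$.

\begin{lemma}\label{l.sum}
Let $R\ge\ell$. For each $x\in\G$, let $Y_x$ be a centered $\F(B(x,R))$-measurable random variable, with $|Y_x|$ bounded by a deterministic integrable function of $x$. Then
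\[
\Big\|\int_\G Y_x\,dx\Big\|_{(s)}\le CR^{\frac Q2}\Big(\int_\G\|Y_x\|_{(s)}^2\,dx\Big)^{\frac12}.
\]
The same holds with $2$ in place of $s$.
\end{lemma}

\begin{proof}
Let $s':=s/(s-1)\ge2$. A centered variable with $\|X\|_{(s)}\le\theta$ satisfies $\log\E[\exp(tX)]\le C(|t\theta|^2+|t\theta|^{s'})$; see \cite[Appendix A]{AKMbook}. By Chernoff's bound, independent centered variables thus satisfy $\|\sum X_i\|_{(s)}^2\le C\sum\|X_i\|_{(s)}^2$.

Take a maximal $R$-separated subset of $\G$, and partition $\G$ into cells $U_z\subseteq B(z,R)$ indexed by its points. We can color these points with at most $C$ colors so that points of the same color are at distance at least $5R$. Within one color, the variables $\int_{U_z}Y_x\,dx$ are independent. The square of the norm of each is at most $CR^Q\int_{U_z}\|Y_x\|_{(s)}^2\,dx$, and the result follows.
\end{proof}

\subsection{Stationary fields and the homogenized matrix}
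A random field $f$ is \emph{stationary} if $f(yx,\a)=f(x,\a(y\,\cdot))$ for every $y$ and almost every $x$. Its expectation is then a constant, denoted by $\E[f]$. If $u,\nabla u,F$ and $\nabla\cdot F$ are stationary and square integrable, then
\begin{equation}\label{e.ibp}
\E[\nabla u]=0,\qquad \E[u\,\nabla\cdot F]=-\E[\nabla u\cdot F].
\end{equation}
To see this, integrate by parts against $\psi$ and use $\int\nabla\psi=0$.

Let $\mathcal L^2_{\rm pot}$ be the closure in mean square of the set of gradients of such fields $u$. The gradient of the corrector is the element $\nabla\phi_e\in\mathcal L^2_{\rm pot}$ whose flux $q_e:=\a(e+\nabla\phi_e)$ is divergence-free. It is unique by \eqref{e.ibp}, and we construct it in Proposition~\ref{p.series}. By \eqref{e.PS}, it is almost surely the gradient of a function in $H^1_{\rm loc}$. The homogenized matrix is defined by
\[
\ah e:=\E[q_e].
\]
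By \eqref{e.ibp}, we have $e'\cdot\ah e=\E[(e'+\nabla\phi_{e'})\cdot\a(e+\nabla\phi_e)]$, and $\nabla\phi_e$ minimizes the energy over $\mathcal L^2_{\rm pot}$. Hence $\ah$ is symmetric and $\Lambda^{-1}\le\ah\le\Lambda$. Replacing $\a$ by $\a\circ\delta_\lambda$ replaces $\nabla\phi_e$ by $(\nabla\phi_e)\circ\delta_\lambda$ and leaves $\ah$ unchanged.

All these objects are linear in $e$. From now on, $e$ is one of $e_1,\ldots,e_m$, and we usually omit it from the notation.

\section{Multiscale construction of the corrector}\label{s.multi}

We begin by defining $P_k:=(1+r_k^2L)^{-1}$ on data that do not decay. Let $\nu_0:=(4\Lambda)^{-1/2}$.

\begin{lemma}[Weighted resolvent estimates]\label{l.weight}
For tempered $f$ and $F$, the equation $u+r_k^2Lu=f+\nabla\cdot F$ has a unique solution $u=P_k(f+\nabla\cdot F)$ such that $u$ and $\nabla u$ are tempered. If the data are localized, so are $u$ and $\nabla u$. Moreover, if $w=\exp(-\nu d(x,\cdot))$ with $0<\nu\le\nu_0/r_k$, then for every $0\le i\le k$,
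\begin{equation}\label{e.product}
\|w\,P_k\cdots P_i\nabla\cdot F\|\le Cr_k^{-1}\|wF\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $w=\exp(\pm\nu d(x,\cdot))$ with $\nu r\le\nu_0$. Testing $u+r^2Lu=f+\nabla\cdot F$ with $w^2u$, and writing $M^2:=\int w^2\nabla u\cdot\a\nabla u$, we get
\[
\|wu\|^2+r^2M^2-2\sqrt\Lambda\,\nu r^2M\|wu\|\le\|wf\|\|wu\|+\|wF\|\big(\sqrt\Lambda M+2\nu\|wu\|\big).
\]
The left side is at least $\frac12(\|wu\|^2+r^2M^2)$. The Lax--Milgram lemma thus gives existence and uniqueness in each weighted space, with
\[
\|wu\|+r\|w\nabla u\|\le C\big(\|wf\|+r^{-1}\|wF\|\big).
\]
These spaces are nested, so the solutions agree. This proves the first two claims.

The left side is also at least $(1-\Lambda\nu^2r^2)\|wu\|^2$. For the weight in \eqref{e.product} and $j\le k$, it follows that
\[
\|wP_jf\|\le(1-4^{j-k-1})^{-1}\|wf\|.
\]
The product of these factors over $j\le k$ is bounded. The identity $(r_k^2-r_j^2)P_kP_j=r_k^2P_k-r_j^2P_j$ shows that the resolvents commute. We obtain \eqref{e.product} by applying $P_k$ first.
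\end{proof}

The fields $v_k=P_k\cdots P_0\nabla\cdot(\a e)$ are therefore well defined and stationary. We set $\phi_{-1}:=0$ and
\[
\phi_k:=\sum_{j=0}^kr_j^2v_j,\qquad q_k:=\a(e+\nabla\phi_k).
\]
Summing the equations \eqref{e.vk} gives
\begin{equation}\label{e.div}
\nabla\cdot q_k=v_k.
\end{equation}

\begin{lemma}[Deterministic bounds and localization]\label{l.det}
For every $k\in\N$ and every ball $B$ of radius at least $r_k$,
\begin{equation}\label{e.det}
r_k\|v_k\|_{\uL(B)}+r_k^{-1}\|\phi_k\|_{\uL(B)}+\|\nabla\phi_k\|_{\uL(B)}\le C.
\end{equation}
Let $\a'$ be a coefficient field with the same bounds as $\a$ that coincides with $\a$ on $B(x,R)$, and mark the associated objects with a prime. For $0\le j\le k$,
\begin{equation}\label{e.loc}
\|\nabla\phi_j-\nabla\phi_j'\|_{\uL(B(x,r_k))}\le C(k+1)\exp(-cR/r_k).
\end{equation}
\end{lemma}

\begin{proof}
Let $w:=\exp(-\nu_0d(x,\cdot)/r_k)$, so that $\|w\|\le Cr_k^{Q/2}$. The bound on $v_k$ follows from \eqref{e.product}, and the bound on $\phi_k$ by summation. The bound on $\nabla\phi_k$ follows from \eqref{e.div} and \eqref{e.cacc}.

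For \eqref{e.loc}, we may assume that $R\ge2r_k$. Set $F_{-1}:=(\a-\a')e$ and $F_i:=(\a-\a')\nabla(\phi_i'-\phi_{i-1}')$. Then $v_{-1}-v_{-1}'=\nabla\cdot F_{-1}$ and
\[
v_i-v_i'=P_i\big(v_{i-1}-v_{i-1}'+\nabla\cdot F_i\big).
\]
For $i\le k$, the field $F_i$ vanishes on $B(x,R)$ and is bounded in $\uL$ on every ball of radius $r_k$. Hence $\|wF_i\|\le Cr_k^{Q/2}\exp(-cR/r_k)$. Iterating the recursion and applying \eqref{e.product} to each term, we find for $j\le k$ that
\[
r_j\|w(v_j-v_j')\|+r_j^{-1}\|w(\phi_j-\phi_j')\|\le C(k+1)r_k^{\frac Q2}\exp(-cR/r_k).
\]
Since $L(\phi_j-\phi_j')=v_j'-v_j$ in $B(x,2r_k)$, we conclude with \eqref{e.cacc}.
\end{proof}

The next identity is the counterpart on $\G$ of the representation in \cite{Mou,HMS}.

\begin{proposition}[Series for the homogenized matrix]\label{p.series}
The fields $\nabla\phi_k$ converge in mean square to $\nabla\phi$, and
\begin{equation}\label{e.series}
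e\cdot\ah e=\E[e\cdot\a e]-\sum_{k=0}^\infty\Big(2r_k^2\,\E[v_k^2]+r_k^4\,\E[\nabla v_k\cdot\a\nabla v_k]\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal E_k:=\E[(e+\nabla\phi_k)\cdot\a(e+\nabla\phi_k)]$. For $-1\le k<n$ and $z:=\phi_n-\phi_k$, we expand the square and use \eqref{e.ibp} and \eqref{e.div} to get
\[
\mathcal E_k-\mathcal E_n=2\,\E[zv_n]+\E[\nabla z\cdot\a\nabla z].
\]
For $k=n-1$, the right side is the $n$-th term of the series in \eqref{e.series}. Thus $(\mathcal E_n)$ decreases to a limit, and $r_n^2\E[v_n^2]\to0$. For general $k<n$, we have $\E[z^2]\le Cr_n^2$ by \eqref{e.det}. The same identity then shows that $(\nabla\phi_n)$ is a Cauchy sequence. The limiting flux is divergence-free by \eqref{e.div}, and $\mathcal E_n\to e\cdot\ah e$.
\end{proof}

We decompose the commutator $(\a-\ah)(e+\nabla\phi)$ into the fields
\[
\Xi_0:=(\a-\ah)(e+\nabla\phi_0),\qquad \Xi_k:=r_k^2(\a-\ah)\nabla v_k\quad(k\ge1).
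\]

\begin{lemma}[Stochastic cancellations]\label{l.cancel}
Let $F$ be $q_k$ or $\Xi_k$, and let $g$ be a deterministic localized vector field. Set $\theta(x):=\|\int\psi_{x,r_k}\,g\cdot F\|_{(s)}$. For every $K\ge1$,
\[
\Big\|\int_\G g\cdot(F-\E[F])\Big\|_{(s)}\le C(Kr_k)^{\frac Q2}\Big(\|\theta\|+(k+1)\exp(-cK)\|g\|\Big).
\]
Moreover, we always have $\|\theta\|\le C\|g\|$.
\end{lemma}

\begin{proof}
Write $Y_x:=\int\psi_{x,r_k}\,g\cdot F$ and $G(x):=\|g\|_{\uL(B(x,r_k))}$. Then $\int g\cdot F=\int Y_x\,dx$, the function $G$ is integrable, and $\|G\|=\|g\|$. By \eqref{e.det}, we have $|Y_x|\le CG(x)$, which gives the last claim.

Let $Y_x^i$ be the same quantity computed with the coefficient field equal to $\a$ on $B(x,2^iKr_k)$ and to $\Id$ elsewhere, the matrix $\ah$ being kept fixed. It is $\F(B(x,2^iKr_k))$-measurable, and \eqref{e.loc} gives
\[
|Y_x-Y_x^i|\le C(k+1)\exp(-c2^iK)\,G(x).
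\]
We write $Y_x=Y_x^0+\sum_{i\ge0}(Y_x^{i+1}-Y_x^i)$, center each term, and apply Lemma~\ref{l.sum}. The result follows from $\sum_i2^{iQ/2}\exp(-c2^iK)\le C\exp(-cK)$.
\end{proof}

\section{Weak estimates on the commutator}\label{s.coarse}

For $u\in H^1(B(x,\rho))$ such that $Lu\in L^2(B(x,\rho))$, we set
\[
\mathcal N(u;x,\rho):=\|\nabla u\|_{\uL(B(x,\rho))}+\rho\|Lu\|_{\uL(B(x,\rho))}.
\]
The \emph{defect} $D(x,\rho)$ is the smallest constant such that, for all these $u$,
\[
\Big|\int\psi_{x,\rho}\,(\a-\ah)\nabla u\Big|\le D(x,\rho)\,\mathcal N(u;x,\rho).
\]
It is stationary in $x$ and bounded by $C$. It is also $\F(B(x,\rho))$-measurable, since it suffices to test the solutions of Dirichlet problems with data in a countable dense set. We first show that one small term $v_j$ forces the defect to be small. Let
\[
\omega_j:=\max_e\,r_j\,\E[v_j^2]^{\frac12}.
\]

\begin{proposition}[Mean of the defect]\label{p.defect}
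For every $j\in\N$ and $\rho>0$,
\begin{equation}\label{e.defect}
\E[D(0,\rho)]\le C\,\frac{\rho}{r_j}\,\omega_j+C\Big(\frac{r_j\log(j+3)}{\rho}\Big)^{\frac12}.
\end{equation}
\end{proposition}

\begin{proof}
Let $r_j':=r_j\log(j+3)$. As $D$ is bounded, we may assume that $\rho\ge r_j'$. We set $\sigma:=(r_j'\rho)^{1/2}$ and $\zeta:=\psi_{0,\rho}$. Let $\b$ be the matrix such that $\b^Te=\E[q_j]$ for each $e$, and let $\tilde q_j:=q_j-\E[q_j]$.

\emph{Step 1.} We prove the estimate with $\b$ in place of $\ah$. We may assume that $u$ has mean zero on $B_\rho$. Using the symmetry of $\a$ and \eqref{e.div}, we have
\begin{align*}
e\cdot\int\zeta(\a-\b)\nabla u&=\int\zeta\,\tilde q_j\cdot\nabla u-\int\zeta\,\nabla\phi_j\cdot\a\nabla u\\
&=-\int\zeta uv_j-\int u\nabla\zeta\cdot\tilde q_j-\int\zeta\phi_jLu+\int\phi_j\nabla\zeta\cdot\a\nabla u.
\end{align*}
Write $\mathcal N:=\mathcal N(u;0,\rho)$. By the Poincar\'e inequality, the first term is at most $C\rho\|v_j\|_{\uL(B_\rho)}\mathcal N$ in absolute value. By \eqref{e.det}, the last two are at most $C(r_j/\rho)\mathcal N$.

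For the second term, the field $h:=u\nabla\zeta\in H^1_0(B_\rho;\R^m)$ satisfies $\|h\|+\rho\|\nabla h\|\le C\rho^{-Q/2}\mathcal N$. By \eqref{e.moll} and \eqref{e.det},
\[
\Big|\int h\cdot\tilde q_j\Big|\le\Big|\int(h-(h)_\sigma)\cdot\tilde q_j\Big|+\Big|\int h\cdot(\tilde q_j)_\sigma\Big|\le C\Big(\frac\sigma\rho+\|(\tilde q_j)_\sigma\|_{\uL(B_\rho)}\Big)\mathcal N.
\]
Altogether, $|\int\zeta(\a-\b)\nabla u|\le Z\mathcal N$, where
\[
Z:=C\sum_e\Big(\rho\|v_j\|_{\uL(B_\rho)}+\frac\sigma\rho+\|(\tilde q_j)_\sigma\|_{\uL(B_\rho)}\Big).
\]
Lemma~\ref{l.cancel} with $K=C\log(j+3)$ gives $\E[|(\tilde q_j)_\sigma|^2]\le C(r_j'/\sigma)^Q$. Since $r_j'/\sigma=\sigma/\rho=(r_j'/\rho)^{1/2}$, the quantity $\E[Z^2]^{1/2}$ is bounded by the right side of \eqref{e.defect}.

\emph{Step 2.} We compare $\b$ with $\ah$. Apply Step 1 to a function $u$ with $\nabla u=e+\nabla\phi_e$, for which $Lu=0$. The expectation of $\int\zeta(\a-\b)\nabla u$ is $(\ah-\b)e$. By the Cauchy--Schwarz inequality, $|\ah-\b|\le C\E[Z^2]^{1/2}$. Since $D(0,\rho)\le Z+C|\ah-\b|$, the proof is complete.
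\end{proof}

A small mean defect on one scale gives a bound on all larger scales, with very high probability. We record this bound through the deterministic quantity
\begin{equation}\label{e.beta}
\beta(r):=\inf\Big\{\frac\rho r+t^{\frac1Q}+r^{\frac Q2}\,t^{-\frac2s}\Big(\frac\rho r\Big)^{\frac Qs}\ :\ \ell\le\rho\le r,\ t>0,\ t\ge\E[D(0,\rho)]\Big\}.
\end{equation}

\begin{proposition}[Weak bound on the commutator]\label{p.weak}
Let $r\ge1$, and let $u$ be a random function such that $\mathcal N:=\mathcal N(u;x,2r)$ is bounded by a constant $M$. For every deterministic $h\in H^1_0(B(x,r);\R^m)$,
\[
\Big\|\fint_{B(x,r)}h\cdot(\a-\ah)\nabla u\Big\|_{(s)}\le C\beta(r)\big(\|\mathcal N\|_{(s)}+Mr^{-\frac Q2}\big)\,r\|\nabla h\|_{\uL(B(x,r))}.
\]
\end{proposition}

\begin{proof}
Write $B:=B(x,r)$ and $\Xi:=(\a-\ah)\nabla u$, and normalize $r\|\nabla h\|_{\uL(B)}=1$. Let $(\rho,t)$ be admissible in \eqref{e.beta}. By \eqref{e.moll} and the definition of $D$,
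\[
\Big|\fint_Bh\cdot\Xi\Big|\le C\frac\rho r\mathcal N+\Big|\fint_Bh\cdot(\Xi)_\rho\Big|\le C\frac\rho r\mathcal N+\fint_B|h(y)|\,D(y,\rho)\,\mathcal N(u;y,\rho)\,dy.
\]
Fubini's theorem gives $\fint_B\mathcal N(u;y,\rho)^2\,dy\le C\mathcal N^2$. We apply H\"older's inequality with exponents $\frac{2Q}{Q-2}$, $Q$ and $2$. By the Sobolev inequality and the boundedness of $D$, we obtain
\begin{equation}\label{e.pathwise}
\Big|\fint_Bh\cdot\Xi\Big|\le C\bigg(\frac\rho r+\Big(\fint_BD(y,\rho)\,dy\Big)^{\frac1Q}\bigg)\mathcal N.
\end{equation}
By Lemma~\ref{l.sum} with exponent $2$, the event $E:=\{\fint_BD(y,\rho)\,dy>2t\}$ has probability at most $2\exp(-ct^2(r/\rho)^Q)$. Hence $\|\mathbf 1_E\|_{(s)}\le Ct^{-2/s}(\rho/r)^{Q/s}$. The right side of \eqref{e.pathwise} is at most $C(\rho/r+t^{1/Q})\mathcal N+CM\mathbf 1_E$, and the result follows.
\end{proof}

We now show that $\beta$ can be made uniformly small by a change of scale that does not depend on the law.

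\begin{lemma}[Choice of the initial scale]\label{l.start}
For every $\eta>0$, there exists $\lambda(\eta,s,\Lambda,\G)\ge1$ such that the field $\a\circ\delta_\lambda$, with range $\ell=1/\lambda$, satisfies $\sup_{r\ge1}\beta(r)\le\eta$.
\end{lemma}

\begin{proof}
Let $t:=(\eta/2)^Q$. By \eqref{e.series}, we have $\sum_j\omega_j^2\le C$. For each $J\ge1$, there is thus some $j<J$ with $\omega_j\le CJ^{-1/2}$. For $\rho_0:=J^{1/4}r_j$, Proposition~\ref{p.defect} gives
\[
\E[D(0,\rho_0)]\le CJ^{-\frac14}+CJ^{-\frac18}\log^{\frac12}(J+3).
\]
We fix $J(\eta,s,\Lambda,\G)$ such that this is at most $t$. Note that $1\le\rho_0\le J^{1/4}2^J$.

The defect of $\a\circ\delta_\lambda$ on scale $\rho_0/\lambda$ equals that of $\a$ on scale $\rho_0$. For $\lambda\ge\rho_0$ and $r\ge1$, the pair $(\rho_0/\lambda,t)$ is therefore admissible for the rescaled field. Since $s<2$, we get
\[
\beta(r)\le\frac{\rho_0}\lambda+\frac\eta2+t^{-\frac2s}\Big(\frac{\rho_0}\lambda\Big)^{\frac Qs}.
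\]
It remains to take $\lambda$ large in terms of $J$ and $\eta$.
\end{proof}

\section{Quantitative estimates across scales}\label{s.quant}

The aim of this section is to bound, uniformly in $k$, the quantities
\[
A_k:=\max_e\,r_k^{1+\frac Q2}\,\big\|\,\|v_k\|_{\uL(B_{r_k})}\big\|_{(s)}.
\]
By \eqref{e.det}, each $A_k$ is finite and $A_0\le C$. For $k\ge1$, the function $r_k^2v_k$ solves $L(r_k^2v_k)=v_{k-1}-v_k$. By \eqref{e.cacc},
\[
\mathcal N_k(x):=\mathcal N(r_k^2v_k;x,2r_k)\le Cr_k\big(\|v_{k-1}\|_{\uL(B(x,4r_k))}+\|v_k\|_{\uL(B(x,4r_k))}\big).
\]
Using \eqref{e.det}, a covering and stationarity, we deduce that
\begin{equation}\label{e.Nk}
\mathcal N_k(x)\le C,\qquad \|\mathcal N_k(x)\|_{(s)}\le Cr_k^{-\frac Q2}(A_{k-1}+A_k).
\end{equation}
We set $b_0:=1$ and, for $k\ge1$,
\[
b_k:=2^{-k}+k^{\frac Q2}\beta(r_k)(1+A_{k-1}+A_k).
\]

\begin{lemma}\label{l.Xi}
For every $k\in\N$ and every deterministic localized $g\in H^1(\G;\R^m)$,
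\[
\Big\|\int_\G g\cdot(\Xi_k-\E[\Xi_k])\Big\|_{(s)}\le Cb_k\big(\|g\|+r_k\|\nabla g\|\big).
\]
\end{lemma}

\begin{proof}
For $k=0$, this is Lemma~\ref{l.cancel} with $K=1$. For $k\ge1$, we apply Proposition~\ref{p.weak} with $u=r_k^2v_k$ and $h=|B_{r_k}|\psi_{x,r_k}g$. By \eqref{e.Nk}, the function $\theta$ of Lemma~\ref{l.cancel} satisfies
\[
\theta(x)\le C\beta(r_k)r_k^{-\frac Q2}(1+A_{k-1}+A_k)\big(\|g\|_{\uL(B(x,r_k))}+r_k\|\nabla g\|_{\uL(B(x,r_k))}\big).
\]
We then apply that lemma with $K=C'k$, where $C'$ is large enough that $(Kr_k)^{Q/2}(k+1)\exp(-cK)\le C2^{-k}$.
\end{proof}

Let $\bar P_k:=(1+r_k^2\bar L)^{-1}$ and $\bar P_{k,n}:=\bar P_k\cdots\bar P_n$. These operators are contractions of $L^2$ that commute with $\bar L^{1/2}$ and $\bar L$. Since $\|\bar L^{1/2}f\|$ is comparable to $\|\nabla f\|$, and by \eqref{e.H2},
\begin{equation}\label{e.Pbar}
\|\nabla\bar P_{k,n}f\|\le C\|\nabla f\|,\qquad \|\nabla^2\bar P_{k,n}f\|\le C\|\nabla^2f\|.
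\end{equation}

\begin{lemma}[Comparison with the homogenized resolvents]\label{l.duhamel}
For every compactly supported $f\in L^2(\G)$ and $n\in\N$,
\[
\int_\G fv_n=-\sum_{k=0}^n\int_\G\nabla\bar P_{k,n}f\cdot(\Xi_k-\E[\Xi_k]).
\]
\end{lemma}

\begin{proof}
The equations \eqref{e.vk} can be rewritten as
\[
(1+\bar L)v_0=\nabla\cdot\Xi_0,\qquad (1+r_k^2\bar L)v_k=v_{k-1}+\nabla\cdot\Xi_k\quad(k\ge1).
\]
Let $f_k:=\bar P_{k,n}f$ and $f_{n+1}:=f$. By Lemma~\ref{l.weight} for the coefficients $\ah$, both $f_k$ and $\nabla f_k$ are localized for $k\le n$. We may therefore test the $k$-th equation with $f_k$. This gives
\[
\int f_{k+1}v_k=\int f_kv_{k-1}-\int\nabla f_k\cdot\Xi_k,
\]
where the first term on the right is absent for $k=0$. We sum over $k$ and use that $\int\nabla f_k=0$.
\end{proof}

\begin{proposition}[Optimal decay of $v_k$]\label{p.main}
There exist $\eta>0$, $\vartheta>0$ and $C<\infty$, depending only on $(s,\Lambda,\G)$, such that if $\sup_{r\ge1}\beta(r)\le\eta$, then
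\[
\sup_{k\in\N}A_k\le C,\qquad \beta(r_k)\le Cr_k^{-\vartheta}\quad(k\ge1),\qquad \sum_{k=0}^\infty b_k\le C.
\]
\end{proposition}

\begin{proof}
The proof has three steps. The constants in the first two do not depend on $\eta$.

\emph{Step 1.} We show that there exists $C_1\ge1$ such that, for every $n\ge1$,
\begin{equation}\label{e.rec}
A_n\le\frac14(A_{n-1}+A_n)+C_1+C_1\sum_{k=1}^nk^{\frac Q2}\beta(r_k)(1+A_{k-1}+A_k).
\end{equation}
Let $\kappa\in(0,1]$ and $\rho:=\kappa r_n$. By \eqref{e.moll},
\[
r_n\|v_n\|_{\uL(B_{r_n})}\le r_n\|(v_n)_\rho\|_{\uL(B_{r_n})}+C\kappa\,\mathcal N_n(0).
\]
For $f=\psi_{y,\rho}$, we have $\|\nabla f\|+r_n\|\nabla^2f\|\le C\kappa^{-2-Q/2}r_n^{-1-Q/2}$. Lemmas~\ref{l.Xi} and~\ref{l.duhamel} and \eqref{e.Pbar} then give
\[
\|(v_n)_\rho(y)\|_{(s)}\le C\kappa^{-2-\frac Q2}\,r_n^{-1-\frac Q2}\sum_{k=0}^nb_k.
\]
Using \eqref{e.mink} and \eqref{e.Nk}, we arrive at
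\[
A_n\le C\kappa(A_{n-1}+A_n)+C\kappa^{-2-\frac Q2}\sum_{k=0}^nb_k.
\]
Fixing $\kappa$ small enough yields \eqref{e.rec}.

\emph{Step 2.} Let $\gamma:=\frac14(\frac1s-\frac12)\in(0,\frac18)$ and $\vartheta:=\gamma/(5Q)$. We show that there exists $C_2$ such that, for every $A\ge1$ and $k\ge1$,
\begin{equation}\label{e.feedback}
\max_{j<k}A_j\le A\quad\Longrightarrow\quad\beta(r_k)\le C_2Ar_k^{-\vartheta}.
\end{equation}
Take $j:=\lfloor\gamma k\rfloor<k$ and $\rho:=r_j^{3/2}$. Then $\frac12r_k^\gamma\le r_j\le r_k^\gamma$ and $1\le\rho\le r_k^{1/2}$. Since $\omega_j\le CAr_j^{-Q/2}$, Proposition~\ref{p.defect} gives
\[
\E[D(0,\rho)]\le CAr_j^{-1}+Cr_j^{-\frac14}\log^{\frac12}(j+3)\le CAr_j^{-\frac15}=:t,
\]
where we take $C\ge1$. We insert this pair $(\rho,t)$ into \eqref{e.beta}. The first two terms are at most $CAr_k^{-\vartheta}$. As $\frac Q2-\frac Qs=-4Q\gamma$, the third is at most
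\[
r_k^{-4Q\gamma}\,r_j^{\frac25+\frac{3Q}2}\le r_k^{-2Q\gamma}.
\]
This proves \eqref{e.feedback}.

\emph{Step 3.} We close the induction. Fix a constant $A\ge8C_1$ that exceeds the deterministic bound on $A_0$. By dominated convergence, we can then choose $\eta>0$ such that
\[
\sum_{k=1}^\infty k^{\frac Q2}\min\big(\eta,\,C_2Ar_k^{-\vartheta}\big)\le\frac1{24C_1}.
\]
Suppose that $A_n>A$ for some $n$, and take the smallest such $n$. Then \eqref{e.feedback} applies to every $k\in\{1,\ldots,n\}$, and $1+A_{k-1}+A_k\le3A_n$ for these $k$. By \eqref{e.rec},
\[
A_n\le\tfrac12A_n+\tfrac18A_n+\tfrac18A_n.
\]
This is impossible, since $0<A_n<\infty$. Hence $A_n\le A$ for all $n$. The other two claims follow from \eqref{e.feedback}.
\end{proof}

\section{Correctors and homogenization error}\label{s.proofs}

Proposition~\ref{p.main} controls $v_k$ on balls of radius $r_k$. To sum the series on a fixed ball, we need a small gain on smaller balls.

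\begin{lemma}[Hole filling]\label{l.hole}
There exists $\alpha(\Lambda,\G)>0$ such that, for every $0\le n<k$ and $u\in H^1(B_{2r_k})$ with $Lu\in L^2(B_{2r_k})$,
\[
r_n^{-1}\|u\|_{L^2(B_{r_n})}+\|\nabla u\|_{L^2(B_{r_n})}\le C\Big(\frac{r_n}{r_k}\Big)^\alpha\Big(r_k^{-1}\|u\|_{L^2(B_{2r_k})}+r_k\|Lu\|_{L^2(B_{2r_k})}\Big).
\]
\end{lemma}

\begin{proof}
Let $p:=2Q/(Q-2)$ and $M:=\|Lu\|_{L^2(B_{2r_k})}$. For $r\le r_k$, let $\chi$ be a cutoff between $B_r$ and $B_{2r}$. We have
\[
\int\nabla(\chi u)\cdot\a\nabla(\chi u)=\int\chi^2uLu+\int u^2\nabla\chi\cdot\a\nabla\chi.
\]
By the Sobolev and H\"older inequalities,
\begin{equation}\label{e.hole}
\|u\|_{L^p(B_r)}+\|\nabla u\|_{L^2(B_r)}\le Cr^{-1}\|u\|_{L^2(B_{2r}\setminus B_r)}+CrM\le C\|u\|_{L^p(B_{2r}\setminus B_r)}+CrM.
\end{equation}
Thus $I(r):=\int_{B_r}|u|^p$ satisfies $I(r)\le C(I(2r)-I(r))+C(rM)^p$. Rearranging gives $I(r)\le\frac C{C+1}I(2r)+(rM)^p$. By iteration, there is $\alpha>0$ such that
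\[
I(r_j)^{\frac1p}\le C(r_j/r_k)^\alpha\big(I(r_k)^{\frac1p}+r_kM\big)\qquad(j\le k).
\]
We bound $I(r_k)$ by the first inequality in \eqref{e.hole}. The lemma then follows from \eqref{e.hole} with $r=r_n$ and from H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.corr}]
Let $\eta$ be as in Proposition~\ref{p.main}, and let $\lambda$ be given by Lemma~\ref{l.start}. The theorem for $\a\circ\delta_\lambda$ implies the theorem for $\a$, with a constant depending on $\lambda$; for $1\le r\le\lambda$, we simply view $g$ as an element of $H^1_0(B_\lambda)$. We may thus assume the conclusions of Proposition~\ref{p.main}.

\emph{Step 1.} We sum the large scales. Apply Lemma~\ref{l.hole} to $u=r_k^2v_k$. The last factor on the right side has $\|\cdot\|_{(s)}$-norm at most $C(A_{k-1}+A_k)\le C$. The series $\phi:=\sum_kr_k^2v_k$ therefore converges in $H^1_{\rm loc}$, almost surely and in mean square. For every $n\in\N$,
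\begin{equation}\label{e.tail}
\Big\|\,r_n^{-1}\|\phi-\phi_n\|_{L^2(B_{r_n})}+\|\nabla\phi-\nabla\phi_n\|_{L^2(B_{r_n})}\Big\|_{(s)}\le C.
\end{equation}
The field $\phi$ is stationary and has mean zero, by \eqref{e.div}. It is a corrector by Proposition~\ref{p.series}. Taking $n=0$ and using \eqref{e.det} proves \eqref{e.bounded}.

\emph{Step 2.} We estimate the gradient. Choose $n\in\N$ with $r\le r_n<2r$. Since $\|g\|\le Cr\|\nabla g\|$, the bound \eqref{e.clt} will follow once we show that
\begin{equation}\label{e.goal}
\Big\|\int g\cdot\nabla\phi\Big\|_{(s)}+\Big\|\int g\cdot(q-\ah e)\Big\|_{(s)}\le C\big(\|g\|+r_n\|\nabla g\|\big).
\end{equation}
Let $f:=-\nabla\cdot g$. Applying Lemma~\ref{l.duhamel} to $v_0,\ldots,v_n$ and exchanging the sums, we get
\[
\int g\cdot\nabla\phi_n=-\sum_{k=0}^n\int\nabla h_k\cdot(\Xi_k-\E[\Xi_k]),\qquad h_k:=\sum_{j=k}^nr_j^2\bar P_{k,j}f.
\]
Since $r_j^2\bar L\bar P_j=1-\bar P_j$, we have $\bar Lh_k=(1-\bar P_{k,n})f$. By \eqref{e.H2}, it follows that $\|\nabla^2h_k\|\le C\|\nabla g\|$. Moreover, by \eqref{e.Pbar},
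\[
\Lambda^{-1}\|\nabla h_k\|^2\le\int h_k\bar Lh_k=\int g\cdot\nabla(1-\bar P_{k,n})h_k\le C\|g\|\|\nabla h_k\|.
\]
Lemma~\ref{l.Xi} and the bound $\sum_kb_k\le C$ thus control $\int g\cdot\nabla\phi_n$ as required. Together with \eqref{e.tail}, this bounds the first term in \eqref{e.goal}.

\emph{Step 3.} We estimate the flux. We have
\[
q_n-\E[q_n]=\ah\nabla\phi_n+\sum_{k=0}^n(\Xi_k-\E[\Xi_k]).
\]
The integral of the right side against $g$ is controlled by Step 2 and Lemma~\ref{l.Xi}. By \eqref{e.tail}, the variable $\int g\cdot(q-q_n)$ has norm at most $C\|g\|$, and so does its centered version. Since $\E[q]=\ah e$, this proves \eqref{e.goal}.
\end{proof}

The next lemma is our substitute for the flux corrector.

\begin{lemma}\label{l.flux}
Let $F$ be a component of $q_e-\ah e$. There exists a stationary field $\mathcal X\ge0$ with $\|\mathcal X(x)\|_{(s)}\le C$ such that, almost surely, every compactly supported $\zeta\in H^1(\G)$ satisfies
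\[
\Big|\int_\G F\zeta\Big|\le\int_\G\mathcal X(x)\,\|\nabla\zeta\|_{\uL(B(x,2))}\,dx.
\]
\end{lemma}

\begin{proof}
We first claim that $\psi_{0,1}-\psi_{0,2}=\nabla\cdot\chi$ for some $\chi\in C_c^\infty(\G;\R^m)$. The left side has mean zero. In exponential coordinates, it is thus the Euclidean divergence of a smooth compactly supported vector field. Write this field as $\sum_j\xi_jZ_j$, where $(Z_j)$ is a basis of the whole Lie algebra. The $Z_j$ preserve the measure, so the divergence equals $\sum_jZ_j\xi_j$. Each $Z_j$ is a linear combination of products of the $X_i$, and the claim follows.

By scaling and the symmetry of $\psi$, we have $(F)_{r_n}-(F)_{r_{n+1}}=\nabla\cdot\sigma_n$, where
\[
\sigma_n(x):=r_n^{1-Q}\int\chi\big(\delta_{1/r_n}(y^{-1}x)\big)F(y)\,dy.
\]
By \eqref{e.clt} and stationarity, $\|\sigma_n(x)\|_{(s)}\le Cr_n^{1-Q/2}$ and $\|(F)_{r_n}(x)\|_{(s)}\to0$. Since $Q>2$, the series $\sigma:=\sum_n\sigma_n$ converges, with $\|\sigma(x)\|_{(s)}\le C$ and $\nabla\cdot\sigma=(F)_1$. Therefore
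\[
\int F\zeta=\int F\big(\zeta-(\zeta)_1\big)-\int\sigma\cdot\nabla\zeta.
\]
We write each integral on the right as the integral over $x$ of its average on $B(x,1)$, and apply \eqref{e.moll}. This gives the result with $\mathcal X(x):=C\|F\|_{L^2(B(x,1))}+C\|\sigma\|_{L^2(B(x,1))}$, which is controlled by \eqref{e.bounded} and \eqref{e.mink}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.error}]
We sum over repeated indices. Let $\mathcal X(x)$ now denote the sum of the fields given by Lemma~\ref{l.flux} and of the norms $\|\phi_{e_i}\|_{H^1(B(x,1))}$. Define
\[
\Theta(x):=\sum_{j=1}^3\|\nabla^j\bar u\|_{L^\infty(B(x,2))},\qquad W:=\|(\mathcal X\circ\delta_{1/\ep})\,\Theta\|.
\]
The Sobolev embedding, applied with a cutoff, gives $\|\Theta\|\le C\|\bar u\|_{H^{N+2}}\le C\|f\|_{H^N}$. By \eqref{e.mink}, we have $\|W\|_{(s)}\le C\|f\|_{H^N}$. Averaging over balls of radius $\ep$, we also see that
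\begin{equation}\label{e.phiu}
\|\phi_i^\ep X_i\bar u\|+\|\phi_i^\ep\nabla X_i\bar u\|\le C\ep W,
\end{equation}
and that $w:=\bar u+\phi_i^\ep X_i\bar u$ belongs to $H^1(\G)$ almost surely.

Let $F_i^\ep:=(q_{e_i}-\ah e_i)\circ\delta_{1/\ep}$, which is divergence-free. We have
\[
\a^\ep\nabla w-\ah\nabla\bar u=F_i^\ep X_i\bar u+\phi_i^\ep\a^\ep\nabla X_i\bar u.
\]
For $z:=w-u^\ep$ and $\xi\in C_c^\infty(\G)$, the equations \eqref{e.pde} thus give
\[
\int\big(z\xi+\nabla\xi\cdot\a^\ep\nabla z\big)=\int\phi_i^\ep\big(\xi X_i\bar u+\nabla\xi\cdot\a^\ep\nabla X_i\bar u\big)-\int\xi\,F_i^\ep\cdot\nabla X_i\bar u.
\]
The first integral on the right is at most $C\ep W\|\xi\|_{H^1}$, by \eqref{e.phiu}. For the second, we rescale Lemma~\ref{l.flux} and apply it to $\zeta=\xi X_jX_i\bar u$. This bounds it by
\[
C\ep\int\mathcal X(\delta_{1/\ep}x)\,\Theta(x)\big(\|\xi\|_{\uL(B(x,2\ep))}+\|\nabla\xi\|_{\uL(B(x,2\ep))}\big)\,dx\le C\ep W\|\xi\|_{H^1}.
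\]
By density and coercivity, $\|z\|_{H^1}\le C\ep W$. The bound on $u^\ep-\bar u$ follows from this and \eqref{e.phiu}.
\end{proof}

\section{Sharpness of the rates}\label{s.sharp}

\begin{proposition}\label{p.sharp}
Let $\G$ be any Carnot group with $Q\ge3$.

(1) In the setting of Theorem~\ref{t.error},
\[
\liminf_{\ep\to0}\ep^{-2}\,\E\big[\|u^\ep-\bar u\|^2\big]\ge\frac14\sum_{i,j=1}^m\E[\phi_{e_i}\phi_{e_j}]\int_\G X_i\bar u\,X_j\bar u.
\]
The right side is positive if $f\ne0$ and there is no $e\ne0$ for which $\nabla\cdot(\a e)=0$ almost surely.

(2) There exist a law satisfying our assumptions and $c>0$ such that, for every $n\in\N$,
\[
\E\big[|(\nabla\phi_e)_{r_n}|^2\big]+\E\big[|(q_e-\ah e)_{r_n}|^2\big]\ge c\,r_n^{-Q}.
\]
\end{proposition}

\begin{proof}
(1) Fix $M\ge1$, and let $Th:=h-(h)_{M\ep}$, so that $\|Th\|\le2\|h\|$. We measure errors in $L^2$ with respect to both $x$ and the randomness. By Theorem~\ref{t.error} and \eqref{e.moll}, the difference between $T(u^\ep-\bar u)$ and $T(\phi_i^\ep X_i\bar u)$ is $O(M\ep^2)$. For $M\ep\le1$, the function $X_i\bar u$ varies by at most $CM\ep\,\Theta(x)$ on $B(x,M\ep)$. Hence
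\[
T(u^\ep-\bar u)=\big(\phi_i^\ep-(\phi_i^\ep)_{M\ep}\big)X_i\bar u+O(M\ep^2).
\]
It remains to check that $\E[(\phi)_M^2]\to0$ as $M\to\infty$. This holds because $\phi_n\to\phi$ in mean square, while $\E[(v_k)_M^2]\le CM^{-2}$ by \eqref{e.div}. The last assertion holds because $\phi_e=0$ forces $\nabla\cdot(\a e)=0$.

(2) Let $\Lambda=2$, and let $\lambda$ be as in the proof of Theorem~\ref{t.corr}. Take the indicator function of the union of the balls of radius $\frac12$ around a Poisson process of unit intensity, and let $\mu$ be its composition with $\delta_\lambda$. The covariance of $\mu$ is nonnegative and is bounded below near the diagonal. Thus $\mathrm{Var}[(\mu)_r]\ge cr^{-Q}$ for $r\ge1$.

For $\tau\in(0,1]$, we set $\a:=(1+\tau\mu)\Id$. Proposition~\ref{p.main} applies to this field, uniformly in $\tau$, and we track how the estimates depend on $\tau$. Since $v_{-1}=\tau\nabla\cdot(\mu e)$, the right sides of \eqref{e.det} and \eqref{e.loc} gain a factor $\tau$. In particular, $A_0\le C\tau$ and $\mathcal N_k\le C\tau$. We also have $|\a-\ah|\le C\tau$. Hence Proposition~\ref{p.weak} also holds with $\tau$ in place of $\beta(r)$, and the localization error for $\Xi_k$ in Lemma~\ref{l.cancel} gains a factor $\tau^2$. Lemma~\ref{l.Xi} therefore holds with $b_0=\tau$ and
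\[
b_k=\tau^22^{-k}+k^{\frac Q2}\min(\beta(r_k),\tau)\,(\tau+A_{k-1}+A_k)\qquad(k\ge1).
\]
It also holds for $(\a-\ah)\nabla\phi_0$ in place of $\Xi_0$, with $\tau^2$ in place of $b_0$.

The sequence $(A_k/\tau)$ thus satisfies \eqref{e.rec} with $\min(\beta(r_k),\tau)$ in place of $\beta(r_k)$. Since $\beta(r_k)\le Cr_k^{-\vartheta}$, the sum
\[
S(\tau):=\sum_{k\ge1}k^{\frac Q2}\min(\beta(r_k),\tau)
\]
tends to zero with $\tau$. For small $\tau$, Step 3 of the proof of Proposition~\ref{p.main} then gives $A_k\le C\tau$. Consequently, \eqref{e.tail} also gains a factor $\tau$.

We now decompose
\[
(q-\ah e)-\ah\nabla\phi=(\a-\ah)e+(\a-\ah)\nabla\phi_0+\sum_{k=1}^n\Xi_k+(\a-\ah)\nabla(\phi-\phi_n),
\]
and average against $\psi_{0,r_n}$. The first term on the right has standard deviation at least $c\tau r_n^{-Q/2}$. The sum of the others has standard deviation at most $C\tau(\tau+S(\tau))r_n^{-Q/2}$. Fixing $\tau$ small enough completes the proof.
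\end{proof}

\end{document}
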